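\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}

\newcommand{\Ps}{{\mathbf{P}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\F}{{\mathbf{F}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fn}{{\mathfrak{n}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[Points on general hypersurfaces]{The Lang--Vojta conjecture for general hypersurfaces over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

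\begin{abstract}
Let $K$ be a global function field of characteristic $p$. We prove the Lang--Vojta height bound for separable points, with the lines as exceptional set, for a density one set of hypersurfaces of degree $d$ in $\Ps^n_K$, provided that $d\geq 2n+1$, or that $p>d\geq \frac32n+2$. For $n\geq 8$ and $p>d$ it follows that almost all hypersurfaces have finitely many points over every finite separable extension of $K$ if and only if $d\geq 2n-2$.
\end{abstract}
\maketitle

\section{Introduction}\label{secInt}
Let $X$ be a variety of general type over a number field. Lang \cite{Lang} conjectured that, outside a proper closed subset, $X$ has finitely many points over each number field. Vojta \cite{Voj} predicted that the height of these points is bounded linearly in terms of their logarithmic discriminant. Proofs of Lang's conjecture in characteristic zero have been announced very recently, see the introduction of \cite{GHX2}.

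For a general hypersurface of degree $d$ in $\Ps^n$ one would also like to know what the exceptional set is. Over $\C$ much is known about the geometric and analytic versions of this question. Coskun and Riedl \cite{CR} proved that a very general hypersurface of degree $d\geq \frac32n+1$ is algebraically hyperbolic outside its lines. B\'erczi and Kirwan \cite{BK} proved Kobayashi hyperbolicity of the general hypersurface for $d$ of order $n^4$. Guo, Hou and Xie \cite{GHX1} proved it for almost every hypersurface of degree $d\geq 2n-2$, if $n$ is large. Over the function field of a complex curve, Mourougane \cite{Mou} showed that the rational points of a general, sufficiently moving hypersurface of large degree are not Zariski dense.

Over global fields of characteristic $p$ the conjectures are false as they stand. There are unirational surfaces of general type in $\Ps^3$ \cite{Shi}, and on a variety defined over a finite field the Frobenius iterates of a non-constant point have unbounded height. Under suitable non-isotriviality assumptions there are positive results for curves \cite{Sam,Szp,Kim}, for subvarieties of abelian varieties \cite{Hru} and for varieties with ample cotangent bundle \cite{GR}. Smooth hypersurfaces of dimension at least two belong to none of these classes. We are not aware of a published result that bounds the heights of the points on a general such hypersurface, in any degree.

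In this paper we prove both conjectures, for separable points, for almost all hypersurfaces whose degree is not too small, and we determine the exceptional set. We assume throughout that $n\geq 2$ and that
\begin{equation}\label{eqDeg}
d\geq 2n+1\qquad\mbox{or}\qquad p>d\geq \tfrac32n+2.
\end{equation}

Let $L$ be a function field in one variable, of genus $g_L$. The height of a point $y\in\Ps^\nu(L)$ is
\[ h_L(y)=\sum_v \deg(v)\max_i(-\ord_v y_i),\]
where degrees of places are taken over the full constant field of $L$. The height of a line is the height of its Pl\"ucker point, and the height of a hypersurface is the height of its vector of coefficients. Over a global function field there are finitely many hypersurfaces of degree $d$ and bounded height. Densities refer to the ordering by height.

\begin{theorem}\label{mainThm}
Let $K$ be a global function field of characteristic $p$ and assume \eqref{eqDeg}. There is a constant $C$, and there is a set of density one of hypersurfaces $X\subset\Ps^n_K$ of degree $d$, such that the following hold for every $X$ in this set and every finite separable extension $L/K$.
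\begin{enumerate}
\item Every $P\in X(L)$ satisfies
\[ h_L(P)\leq C\left(g_L+[L:K]\,h_K(X)\right),\]
or lies on a line $\ell\subset X$, defined over $L$, whose height satisfies this bound.
\item The set $X(L)$ is the union of a finite set and of the sets of $L$-points of finitely many lines.
\item If $d\geq 2n-2$, then $X(L)$ is finite.
\end{enumerate}
\end{theorem}

If $n\geq 8$ and $p>d$, then (3) applies to all $d\geq 2n-2$. This range is optimal. Indeed, for $d\leq 2n-3$ the scheme of lines on a general hypersurface is smooth and nonempty \cite[Theorem V.4.3]{Kol}, so almost all hypersurfaces contain a line over a finite separable extension.

The set in Theorem~\ref{mainThm} is defined by a differential inequation. Let $k$ be an algebraically closed field of characteristic $p$ and let $L/k(t)$ be finite and separable. The Hasse derivatives $D_i:L\to L$ are defined by requiring that $a\mapsto \sum D_i(a)\epsilon^i$ is a homomorphism of $k$-algebras $L\to L[[\epsilon]]$, with $D_0=\mathrm{id}$ and $t\mapsto t+\epsilon$. For a form $f$ with coefficients $a_1,\dots,a_N\in L$ let $X_f$ be its zero locus, and put
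\[ B_L(f)=h_L(1:a_1:\dots:a_N)+g_L+[L:k(t)].\]

\begin{theorem}\label{thmHeight}
Assume \eqref{eqDeg}. There are a constant $C$ and a nonzero polynomial $\Phi$ over $k(t)$ in finitely many of the variables $D_ia_j$ with the following property. Let $L/k(t)$ be finite and separable, let $f$ be a form of degree $d$ on $\Ps^n_L$ with $\Phi(f)\neq0$, and let $P\in X_f(L)$. Then $h_L(P)\leq CB_L(f)$, or $P$ lies on a line $\ell\subset X_f$, defined over $L$, with $h_L(\ell)\leq CB_L(f)$.
\end{theorem}

The proof has a geometric part and a counting part. A hypersurface of degree $d$ in $\Ps^{d-2}$ is still of general type. Hence, by a version of Demailly's theorem on jet differentials \cite{Dem}, its points of large height satisfy a differential equation. We apply this to all hypersurfaces in $\Ps^{d-2}$ that have $X_f$ as a linear section. Suppose that the coefficients of $f$ satisfy no differential equation. A tangent space computation then shows that a point of large height cannot exist if $d\geq 2n+1$. In the second case of \eqref{eqDeg} it shows that such a point lies on a line that is contained in $X_f$ or meets $X_f$ in at most two points. We bound the height of this line by running the argument once more. Finally, we show that $\Phi(f)=0$ has density zero by decoupling the derivatives of $f$, as in Poonen's Bertini theorem \cite{Poo}.

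The passage to hypersurfaces of larger dimension is due to Riedl and Yang \cite{RY}, and was refined in \cite{CR}. Their arguments use the dimension theory of complex subvarieties of Grassmannians. Our conditions are differential, they have fractional codimension, and the maps involved can be inseparable. We therefore work with tangent spaces, in the spirit of Voisin \cite{Voi} and of Clemens and Ran \cite{ClR}, in whose work lines with at most two intersection points also appear.

We do not treat inseparable extensions $L/K$, and we do not compute $\Phi$ or $C$. The degrees $d\geq n+2$ that do not satisfy \eqref{eqDeg} are not covered. One should not expect to lower the coefficient $\frac32$ without enlarging the exceptional set, since conics appear for $d\leq\frac32n-1$ (see \cite[Introduction]{CR}).

In Section~\ref{secJet} we construct the differential equations. Section~\ref{secExc} contains the tangent space computations. In Section~\ref{secHei} we prove Theorem~\ref{thmHeight}, and in Section~\ref{secDen} we deduce Theorem~\ref{mainThm}.

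\section{Jet differentials}\label{secJet}
Let $k$ be algebraically closed of characteristic $p$. Put $M=d-2$. By \eqref{eqDeg} we have $M>n$. For $n\leq j\leq M$ we identify $\Ps^j$ with the subspace $x_{j+1}=\dots=x_M=0$ of $\Ps^M$. We write $e_0,e_1,\dots$ for the standard basis and $S_e$ for the space of forms of degree $e$ on the projective space under consideration. For a matrix $\theta$ and a form $F$ we put
\[ \theta\cdot F=\sum_i(\theta x)_i\frac{\partial F}{\partial x_i}.\]

We consider four types of \emph{configurations} $y$ of a form $F\in S_d$ on $\Ps^j$. In the table, $\ell$ is a line, $P$ and $P'$ are points on $\ell$ (if $\ell$ occurs), and $\lambda,\lambda'$ are linear forms on $\ell$ with zeros $P,P'$.
\[
\begin{array}{c|c|l|c}
\mbox{type} & y & \mbox{condition on } F & r_j\\ \hline
\mathrm{I} & P & F(P)=0 & j-1\\
\mathrm{II} & \ell & F|_\ell=0 & 2j-3-d\\
\mathrm{III}_b\ (b=d-1,\,d) & (\ell,P) & \lambda^b \mbox{ divides } F|_\ell & 2j-1-b\\
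\mathrm{IV}_{a,b}\ (a,b\geq2,\ a+b=d) & (\ell,P,P') & \lambda^a\lambda'^b \mbox{ divides } F|_\ell & 2j-d
\end{array}
\]
Whenever one of the types II--IV occurs we assume that $p>d$.

Fix a type. The data $y$ are parametrized by a smooth projective variety $Z_j$, which is covered by affine spaces. We embed $Z_j$ in a projective space by the Pl\"ucker and Segre embeddings. Then $\GL_{j+1}$ acts linearly, and the height of $y$ is the sum of the heights of its constituents. The pairs $(F,y)$ that satisfy the condition form a subbundle $\cY_j$ of the trivial bundle $S_d\times Z_j$. Let $\cE$ be the quotient bundle. The last column of the table is $r_j=\dim Z_j-\rank\cE$.

Let $o\in Z_j$ be the point given by $P=e_0$, $P'=e_1$ and $\ell=\langle e_0,e_1\rangle$. Its orbit $Z_j^\circ$ is all of $Z_j$, except for type IV, where it is the locus $P\neq P'$. Every point of $Z^\circ_j$ over a field $E$ is of the form $\gamma o$ with $\gamma\in\GL_{j+1}(E)$.

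We discard the types for which the proper map $\cY_n\to S_d$ is not surjective. For the remaining types $r_n\geq 0$, hence $r_M\geq1$, and $\cY_M\to S_d$ is surjective as well.

\begin{lemma}\label{lemCan}
The generic fiber $Y$ of $\cY_M\to S_d$ is smooth of dimension $r_M$, and $K_Y$ is nef and big.
\end{lemma}
\begin{proof}
For type I we have a smooth hypersurface with $K_Y=\cO(1)$. Consider the other types. We claim that a general $F$ has the following property: if $u=F|_\ell$ is zero or has at most two distinct zeros, then the map $\theta\mapsto(\theta\cdot F)|_\ell$ from $\mathfrak{gl}_{M+1}$ to the binary forms of degree $d$ is surjective.

Suppose that a nonzero functional $\xi$ vanishes on the image. A general $X_F$ is smooth, so $\xi$ is not a multiple of the evaluation at a point. Hence no nonzero linear form $\lambda$ on $\ell$ satisfies $\xi(\lambda S_{d-1})=0$. The forms $u$ lie in finitely many $\GL_2$-orbits. Since $p>d$, the dimension of such an orbit (which is $0$, $2$ or $3$) equals $\dim\mathfrak{gl}_2\cdot u$. As $\xi$ vanishes on $\mathfrak{gl}_2\cdot u$, the triples $(\ell,u,[\xi])$ form a family of dimension at most $2M-2+d$.

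Fix a triple, with $\ell=\langle e_0,e_1\rangle$, and write $F\equiv F|_\ell+\sum_{i\geq2}x_ih_i(x_0,x_1)$ modulo $(x_2,\dots,x_M)^2$. The equations $F|_\ell=u$ and $\xi(x_0h_i)=\xi(x_1h_i)=0$ are $d+1+2(M-1)$ independent conditions on $F$. This exceeds $2M-2+d$, and the claim follows.

The fiber $\cE_y$ is a quotient of the space of binary forms on $\ell$. So the claim shows that the section of $\cE$ defined by a general $F$ is transverse to the zero section. Hence $Y$ is smooth of dimension $r_M$.

Let $\sigma$ be the Pl\"ucker class and let $H,H'$ be the hyperplane classes of $P,P'$. The Grassmannian has canonical class $-(M+1)\sigma$. Marking $P$ adds $\sigma-2H$, and the line bundle spanned by $\lambda$ has class $\sigma-H$. By adjunction, $K_Y$ is the restriction of
\[
\begin{array}{ll}
\left(\binom{d+1}{2}-M-1\right)\sigma & \mbox{for type II},\\[2pt]
\left(\binom{b}{2}-M\right)\sigma+\left(b(d-b+1)-2\right)H & \mbox{for type III}_b,\\[2pt]
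\left(\binom{d}{2}-M+1\right)\sigma+(a-2)H+(b-2)H' & \mbox{for type IV}_{a,b}.
\end{array}
\]
Since $d\geq 5$, the first two classes are ample. The third is nef, with a positive coefficient of $\sigma$. It is big on $Y$ because $y\mapsto\ell$ is quasi-finite on the dense open subset where $F|_\ell\neq0$.
\end{proof}

The next lemma is a form of Demailly's theorem \cite{Dem}, which Merker \cite{Mer} had obtained for hypersurfaces. Cadorel \cite{Cad} gave an algebraic proof that is valid in characteristic $p$. We need the statement for a sheaf of which we know only the graded pieces, so we include a proof. It uses the splitting principle as in \cite{Cad} and the probabilistic estimate of \cite{Dem}.

\begin{lemma}\label{lemDem}
Let $Y$ be a smooth projective variety of dimension $r\geq1$ over a field, with $K_Y$ nef and big, and let $H$ be a divisor on $Y$. There exist $m$ and $e$ with the following property. Let $\cJ$ be a vector bundle with a filtration whose graded pieces are the bundles
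\[ \Sym^{l_1}\Omega_Y\otimes\dots\otimes\Sym^{l_m}\Omega_Y,\qquad l_1+2l_2+\dots+ml_m\leq e,\]
one for each tuple $(l_1,\dots,l_m)$. Then $H^0(Y,\cJ(-H))\neq0$.
\end{lemma}
\begin{proof}
We may assume that the ground field is algebraically closed and that $Y$ is connected. Let $\pi:Y'\to Y$ be the closure of a rational section of the flag bundle of $\Omega_Y$. Then $\pi_*\cO_{Y'}=\cO_Y$, and $\pi^*\Omega_Y$ is filtered by line bundles $L_1,\dots,L_r$ with $\sum L_i=\pi^*K_Y$. So $\pi^*\cJ(-H)$ is filtered by the line bundles
\[ L(u)=\sum_iu_iL_i-\pi^*H,\qquad u_i=\sum_{j=1}^m n_{ij},\]
one for each array of integers $n_{ij}\geq0$ with $\sum jn_{ij}\leq e$. The function $\chi_1=h^0-h^1$ is superadditive in short exact sequences. It therefore suffices to show that the sum of $\chi_1(L(u))$ over all arrays is positive.

Put $|u|=\sum |u_i|$. On a projective scheme of dimension $r-1$, the cohomology of a combination of finitely many fixed line bundles, with coefficients $O(1+|u|)$, has dimension $O((1+|u|)^{r-1})$. Write each $L_i$ and $\pi^*H$ as a difference of effective Cartier divisors. The restriction sequences then show that adding or subtracting one of these bundles changes $\chi_1$ of such a combination on $Y'$ by $O((1+|u|)^{r-1})$. We pass from $u_1\pi^*K_Y$ to $L(u)$ in $1+\sum|u_i-u_1|$ such steps. Since $K_Y$ is nef, we have $\chi_1(u_1\pi^*K_Y)=u_1^rK_Y^r/r!+O((1+u_1)^{r-1})$ by \cite[Theorem VI.2.15]{Kol}. Hence there are $c_1,c_2>0$, independent of $m$ and $e$, such that
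\[ \chi_1(L(u))\geq\varphi(u)-O(e^{r-1}),\qquad \varphi(u)=c_1u_1^r-c_2|u|^{r-1}\sum_i|u_i-u_1|.\]

Fix $m$ and let $e\to\infty$. The sum of the right hand sides, divided by $e^{rm+r}$, tends to a positive multiple of the integral of $\varphi\big((\sum_jx_{ij}/j)_i\big)$ over the simplex $x_{ij}\geq0$, $\sum x_{ij}\leq1$. Since $\varphi$ is homogeneous, this integral is a positive multiple of the expectation $\mathbf{E}\,\varphi(U)$, where $U_i=\sum_j\xi_{ij}/j$ and the $\xi_{ij}$ are independent exponential variables with mean $1$. Let $\mu=\sum_{j\leq m}1/j$. The quantities
\[ \mathbf{E}\exp\left(\pm\tfrac12(U_i-\mu)\right)=\prod_{j\leq m}\exp\left(\mp\tfrac1{2j}\right)\left(1\mp\tfrac1{2j}\right)^{-1}\]
are bounded independently of $m$. Hence so is each moment of $|U_i-\mu|$. Therefore $\mathbf{E}\,\varphi(U)=c_1\mu^r+O(\mu^{r-1})$, which is positive for large $m$.
\end{proof}

From now on a \emph{function field} is a finite separable extension of $k(t)$. For a place $v$ we put $\ord_v^-(a)=\max(0,-\ord_va)$.

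\begin{lemma}\label{lemPole}
For every $m$ there is a constant $C$ such that every function field $L$ admits integers $\rho_v\geq0$ with $\sum_v\rho_v\leq 2g_L+3[L:k(t)]$ and
\[ \ord_v^-(D_ia)\leq C\left(\ord^-_v(a)+\rho_v\right)\qquad\mbox{for all } a\in L,\ i\leq m \mbox{ and all } v.\]
\end{lemma}
\begin{proof}
Take $\rho_v=\ord_v^-(t)+\max(0,\ord_vdt)$. The divisor of $dt$ has degree $2g_L-2$ and its polar part has degree at most $2[L:k(t)]$. This bounds the sum.

Let $D'_i$ be the Hasse derivatives with respect to a local parameter at $v$. They preserve the valuation ring and lower the order by at most $i$. So $\ord_v^-(D_i'a)\leq(i+1)\ord_v^-(a)$. The chain rule
\[ \sum_iD'_i(a)\epsilon^i=\sum_iD_i(a)\Big(\sum_{j\geq1}D'_j(t)\epsilon^j\Big)^i\]
expresses $D_ia$ as a universal polynomial in $D'_ja$, $D'_jt$ ($j\leq i$) and $(D_1't)^{-1}$. This gives the inequality.
\end{proof}

Let $y_0,\dots,y_\nu$ be the homogeneous coordinates on $Z_M$, numbered so that $y_0$ is not identically zero.

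\begin{proposition}\label{prpJet}
There are an integer $m$, a constant $C$, and a polynomial $\Lambda(F,y)$ over $k$ in the derivatives $D_i$, $i\leq m$, of the coefficients of $F$ and of the functions $y_l/y_0$, with the following properties.
\begin{enumerate}
\item If $L$ is a function field, $(F,y)\in\cY_M(L)$, $y_0\neq0$ and $\Lambda(F,y)\neq0$, then $h_L(y)\leq CB_L(F)$.
\item There is a point $(F,y)\in\cY_M(k(t))$ with $y\in Z_M^\circ$, $y_0\neq0$ and $\Lambda(F,y)\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a $k$-scheme $V$ let $J_mV$ be its scheme of $m$-jets. The homomorphism $a\mapsto\sum_{i\leq m} D_i(a)\epsilon^i$ lifts every $L$-point of $V$ to an $L$-point of $J_mV$. Let $E$ be the field of rational functions on $J_mS_d$, and put
\[ Y=\cY_M\times_{S_d}\operatorname{Spec}E,\qquad J=J_m\cY_M\times_{J_mS_d}\operatorname{Spec}E.\]
(Twisted jet spaces like $J$ were used by Buium \cite{Bui}.) By Lemma~\ref{lemCan}, the map $\cY_M\to S_d$ is smooth along its generic fiber. If $z_1,\dots,z_r$ are relative \'etale coordinates, then $J\to Y$ is locally the affine space with coordinates $z_i^{(j)}$, $1\leq j\leq m$. Give $z_i^{(j)}$ weight $j$. For any other function $z$, the jet $z^{(j)}$ is a polynomial of weight at most $j$ with coefficients in $\cO_Y$. Its terms involving the $z_i^{(j)}$ are $\sum_i(\partial z/\partial z_i)z_i^{(j)}$. So the functions of weight at most $e$ form a vector bundle $\cJ$ on $Y$. Filtering successively by the degree in the $z_i^{(m)}$, in the $z_i^{(m-1)}$, and so on, we obtain the graded pieces of Lemma~\ref{lemDem}.

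Hence for suitable $m$ there is a nonzero section $\omega$ of the pullback of $\cO(-1)$ to $J$. The function $\omega_i=y_i\omega$ is regular where $y_i\neq0$. After multiplying $\omega$ by a nonzero regular function on $J_mS_d$, we may assume that each $\omega_i$ is a polynomial over $k$ in the jets of the coefficients of $F$ and of the $y_l/y_i$. As $\cY_M$ is smooth and irreducible, $J_m\cY_M$ is integral. So the relations $y_l\omega_i=y_i\omega_l$ hold on $J_m\cY_M$ wherever $y_iy_l\neq0$. Put $\Lambda=\omega_0$.

To prove (1), scale the coordinates of $y$ so that $y_0=\Lambda(F,y)$. Then $y_i=\omega_i(F,y)$ whenever $y_i\neq0$. At a place $v$ choose $i$ such that $\ord_vy_i$ is minimal. The $y_l/y_i$ are then integral at $v$. By Lemma~\ref{lemPole}, $-\ord_vy_i$ is at most a constant times $\rho_v+\max_a\ord^-_v(a)$, where $a$ runs over the coefficients of $F$. Summing over $v$ gives (1).

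To prove (2), take a nonempty open subset $U\subset\cY_M$ on which $y\in Z^\circ_M$ and $y_0\neq0$, and which is isomorphic to an open subset of an affine space. The jets of $k(t)$-points are Zariski dense in $J_mU$, because the jet of $\sum_{i\leq m}c_it^i$, with $c_i\in k$, is an invertible linear transform of $(c_i)$. Since $\Lambda$ is a nonzero function on $J_mU$, we obtain (2).
\end{proof}

\section{Exceptional forms}\label{secExc}
For each type fix $\Lambda$ as in Proposition~\ref{prpJet}. Fix a power $Q>1$ of $p$ that exceeds the corresponding integers $m$, and put $\kappa=k(t^Q)$.

\begin{definition}
A \emph{$Q$-field} is a field $E\supset k(t)$ together with a subfield $R\supset\kappa$ such that $1,t,\dots,t^{Q-1}$ is a basis of $E$ over $R$. The \emph{components} of an element of $E$ are its coordinates in this basis.
\end{definition}

A function field $L$ is a $Q$-field with $R=L^Q$. On any $Q$-field we define $D_i$, for $i<Q$, as the $R$-linear map with $D_it^j=\binom ji t^{j-i}$. On a function field this is the Hasse derivative. The vector $(D_ia)_{i<Q}$ is obtained from the components of $a$ by a unipotent matrix over $k[t]$. So polynomials over $k(t)$ in these derivatives are the same as polynomials over $k(t)$ in the components. The components of a product are polynomials in the components of the factors. Those of $a^{-1}=a^{Q-1}/a^Q$ are rational functions of the components of $a$, with denominator $a^Q\in R$.

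Let $V$ be a finite-dimensional $k$-vector space and let $w\in V_E=V\otimes_k E$. Let $R_w\subset R$ be the field generated over $\kappa$ by the components of the coordinates of $w$. Then $E_w=R_w(t)$ is a $Q$-field. To adjoin a \emph{generic} element of $V$ to $E$ means to adjoin its components to $R$ as independent variables. We extend each $\kappa$-derivation $\partial$ of $R$ to $E$ by $\partial t=0$, and we let it act on $V_E$ through the coefficients. Put
\[ T(w)=\{\partial w\mid \partial\in\operatorname{Der}_\kappa(R_w)\}\subset V_{E_w},\qquad c(w)=\dim V-\frac{\trdeg(R_w/\kappa)}{Q}.\]
Since $\kappa^{1/p}=\kappa(t^{Q/p})$ and $t^{Q/p}\notin R$, the extension $R_w/\kappa$ is separable. The map $\partial\mapsto\partial w$ is injective. Hence $T(w)$ is an $R_w$-subspace of $V_{E_w}$ of codimension $Qc(w)$. In general it is not an $E_w$-subspace.

Fix a type. On $\Ps^j$ we use the following notation.
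\begin{itemize}
\item $A_j\subset S_d$ is the fiber of $\cY_j$ over $o$. For $w\in (A_j)_E$ we form $T(w)$ and $c(w)$ with $V=A_j$.
\item $\fg_j$ is the algebra of matrices that preserve each of the linear subspaces constituting $o$. Its invertible elements form the stabilizer of $o$.
\item $I_1$ is the space of linear forms that vanish at $e_0$ for type I, and on $\langle e_0,e_1\rangle$ for the other types. We have $I_1S_{d-1}\subset A_j$, with equality for type I.
\end{itemize}
We omit the field of coefficients if it is clear. An \emph{extension} of a form on $\Ps^j$ is a form on a larger $\Ps^{j+s}$ that restricts to it.

Write the point $y$ of Proposition~\ref{prpJet}(2) as $\gamma_0o$ with $\gamma_0\in\GL_{M+1}(k(t))$. Then
\[ \Psi(w)=\Lambda(w\circ\gamma_0^{-1},\gamma_0o)\]
is a nonzero polynomial over $k(t)$ in the components of $w\in A_M$.

\begin{definition}
A form $w\in(A_j)_E$ is \emph{exceptional} if $\Psi(F\circ\gamma)=0$ for every extension $F$ of $w$ to $\Ps^M_E$ and every invertible $\gamma\in(\fg_M)_E$.
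\end{definition}

Here $\Psi(F\circ\gamma)$ is a polynomial over $E_w$ in the components of $\gamma$ and of the new coefficients of $F$. As $R$ is infinite, $w$ is exceptional if and only if this polynomial is zero. So the notion does not depend on $E$.

Let $w\in(A_j)_E$ and $0\leq s\leq M-j$. Adjoin to $E_w$ the coefficients of a generic extension
\[ F\equiv w+x_{j+1}g_1+\dots+x_{j+s}g_s \mod (x_{j+1},\dots,x_{j+s})^2\]
to $\Ps^{j+s}$, where the $g_i$ are forms on $\Ps^j$, and adjoin a generic $\gamma\in\fg_{j+s}$. Let $(E',R')$ be the resulting $Q$-field. We call $w'=F\circ\gamma\in A_{j+s}$ the \emph{$s$-th enlargement} of $w$. If $w$ is exceptional, then so is $w'$, because every extension of $w'$ to $\Ps^M$ is the composition of an extension of $w$ with $\operatorname{diag}(\gamma,1)\in\fg_M$.

\begin{lemma}\label{lemTan}
Let $\fn$ be the degree $d$ part of the ideal $(x_{j+1},\dots,x_{j+s})$, and let
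\[ T_i=R'T(w)+g_1I_1+\dots+g_iI_1\subset (A_j)_{E'}.\]
Then $R'T(w')\supset(T_s+\fg_j\cdot w+\fn)\circ\gamma$, where $I_1$, $\fg_j$ and $\fn$ are taken over $E'$. Moreover, $T(w')$ contains $(\fg_{j+s})_{E_{w'}}\cdot w'$.
\end{lemma}
\begin{proof}
A $\kappa$-derivation $\partial$ of $R'$ restricts on $R_{w'}$ to an $R'$-linear combination of derivations of $R_{w'}$. So $R'T(w')$ contains
\[ \partial w'=(\partial F+\theta\cdot F)\circ\gamma,\qquad\theta=(\partial\gamma)\gamma^{-1}.\]
As $\partial$ varies, $\partial F$ runs through $R'T(w)+\fn$ and, independently, $\theta$ runs through $(\fg_{j+s})_{E'}$. This algebra contains $\fg_j$, extended by zero, and it contains the maps $x\mapsto l(x)e_{j+i}$ with $l\in I_1$. For the latter we have $\theta\cdot F\equiv lg_i$ modulo $\fn$. This proves the first statement. We also see that $R'T(w')$ contains $(\fg_{j+s}\cdot F)\circ\gamma=\fg_{j+s}\cdot w'$. This inclusion descends from $R'$ to $R_{w'}$.
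\end{proof}

The next lemma adapts an argument of Clemens (see \cite{ClR}) to subspaces that are linear only over $R'$. Although $\rho_i$ below may be a fraction, the codimension of $J$ is an integer.

\begin{lemma}\label{lemGain}
Let $1\leq i\leq s$ and $\rho_i=\frac1Q\dim_{R'}(T_i/T_{i-1})$. There is an $E'$-subspace $J\subset (I_1)_{E'}$ of codimension at most $\rho_i$ such that $JS_{d-1}\subset T_i$.
\end{lemma}
\begin{proof}
The $R'$-subspace $J_0=\{l\in I_1\mid g_il\in T_{i-1}\}$ has codimension $Q\rho_i$. So its $E'$-span $J$ has codimension at most $\rho_i$ over $E'$.

Let $g\in(S_{d-1})_{E'}$. There is a derivation $\partial$ of $R'$ that vanishes on $R_w$ and on the components of $g_1,\dots,g_{i-1}$, and that satisfies $\partial g_i=g$. It preserves $T_{i-1}$, since $T_{i-1}$ is spanned over $R'$ by vectors killed by $\partial$. For $l\in J_0$ we find
\[ gl=\partial(g_il)-g_i\,\partial l\in T_i.\]
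Since $g$ is arbitrary, we obtain $JS_{d-1}\subset T_i$.
\end{proof}

\begin{proposition}\label{prpCodim}
Let $w\in(A_j)_E$ be exceptional and suppose that $A_j=I_1S_{d-1}+\fg_j\cdot w$ over $E$. Then $c(w)>M-j$.
\end{proposition}
\begin{proof}
Suppose that $c(w)\leq s=M-j$, and let $w'\in A_M$ be the $s$-th enlargement. The codimension of $T_s$ in $A_j$ is $Q(c(w)-\rho_1-\dots-\rho_s)$. If all $\rho_i\geq1$, then $T_s=A_j$. Otherwise $T_s\supset I_1S_{d-1}$ by Lemma~\ref{lemGain}. In both cases $T_s+\fg_j\cdot w=A_j$. So Lemma~\ref{lemTan} gives $c(w')=0$, that is, the components of $w'$ are algebraically independent. This contradicts $\Psi(w')=0$.
\end{proof}

\begin{proposition}\label{prpLine}
Assume $p>d\geq\frac32n+2$. Let $w\in(A_n)_E$ be exceptional for type I, with $c(w)\leq n-1$. Then there is a line $\ell\subset\Ps^n$ through $e_0$, defined over $E$, such that $w|_\ell$ is zero or has at most two distinct zeros over $\overline E$.
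\end{proposition}
\begin{proof}
Let $s=M-n-1$. The assumption on $d$ says that $2s\geq n-2$. Let $w'=F\circ\gamma\in A_{M-1}$ be the $s$-th enlargement and put $T=T(w')$. By Proposition~\ref{prpCodim} we have
\begin{equation}\label{eqCod}
c(w')>1.
\end{equation}

\emph{Step 1: $T$ contains the forms vanishing on a line.} By Lemma~\ref{lemTan} we have $c(w')\leq c(w)-\sum\rho_i$. So $\sum\rho_i<n-2\leq2s$, and some $\rho_i$ is less than $2$. By Lemma~\ref{lemGain} there is a line $\ell\subset\Ps^n$ through $e_0$, defined over $E'$, such that $T_s$ contains all forms of degree $d$ that vanish on $\ell$. Then $R'T$ contains all forms of degree $d$ on $\Ps^{M-1}$ that vanish on $\ell'=\gamma^{-1}\ell$.

Consider the $E_{w'}$-subspace $\{l\in I_1\mid lS_{d-1}\subset T\}$. It is cut out by $R_{w'}$-linear conditions, so its formation commutes with the extension $R'/R_{w'}$. By \eqref{eqCod} it is not all of $I_1$. Hence it is the space of linear equations of $\ell'$. Thus $\ell'$ is defined over $E_{w'}$, and $T$ contains the space $I(\ell')$ of forms of degree $d$ that vanish on $\ell'$.

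In the next two steps all coefficients are in $E_{w'}$. After permuting $x_1,\dots,x_{M-1}$, the line $\ell'$ is given by
\[ z_i:=x_i-\alpha_ix_1=0,\qquad 2\leq i\leq M-1.\]
For $G\in T$ let $\partial_G$ be the derivation with $\partial_Gw'=G$.

\emph{Step 2: if $G=z_jg$ with $g\in S_{d-1}$, then $\partial_G\alpha_i=0$ for all $i$.} Take $h\in S_{d-1}$ and put $G'=z_ih$. The commutator of two derivations is a derivation, so $\partial_GG'-\partial_{G'}G\in T$. Modulo $I(\ell')$ this element equals
\[ \partial_{G'}(\alpha_j)\,x_1g-\partial_G(\alpha_i)\,x_1h.\]
Suppose that $\partial_G\alpha_i\neq0$. Since $h$ is arbitrary, we get $x_1S_{d-1}\subset T+E_{w'}x_1g$. Now $A_{M-1}=I(\ell')+x_1S_{d-1}$, so $T$ has codimension at most $Q$. This contradicts \eqref{eqCod}.

\emph{Step 3: a linear relation.} We use $x_0,x_1$ as coordinates on $\ell'$. Put $u=w'|_{\ell'}$ and $h_i=(\partial w'/\partial x_i)|_{\ell'}$. By Lemma~\ref{lemTan}, $T$ contains the $E_{w'}$-subspace $I(\ell')+\fg_{M-1}\cdot w'$. By \eqref{eqCod}, this subspace has codimension at least $2$ in $A_{M-1}$. The quotient $A_{M-1}/I(\ell')$ is the $d$-dimensional space of binary forms of degree $d$ that are divisible by $x_1$. The image of $\fg_{M-1}\cdot w'$ in it contains the $d-1$ forms
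\[ u,\quad x_1\frac{\partial u}{\partial x_0},\quad x_1\frac{\partial u}{\partial x_1},\quad x_1h_2,\ \dots,\ x_1h_{M-1}.\]
So these forms are linearly dependent.

We claim that the first three are already dependent. If not, then some $x_1h_i$ lies in the span $U$ of the forms that precede it. Let $g$ be any binary form of degree $d-1$ and let $G=z_ig$. By Step 2, $\partial_G$ commutes with restriction to $\ell'$. Hence $\partial_Gu=0$, $\partial_Gh_j=0$ for $2\leq j<i$, and $\partial_Gh_i=g$. So $\partial_G$ preserves $U$, and $x_1g\in U$ for all $g$. This is impossible, since $\dim U<d$.

\emph{Step 4: conclusion.} By Step 3 there is a nontrivial relation
\[ cu+x_1\left(c_0\frac{\partial u}{\partial x_0}+c_1\frac{\partial u}{\partial x_1}\right)=0.\]
Suppose that $u\neq0$. Then $(c_0,c_1)\neq(0,0)$. At a zero of $u$ of multiplicity $\mu$, different from $(1:0)$ and $(c_0:c_1)$, the second term would vanish to order exactly $\mu-1$, because $0<\mu<p$. So there is no such zero.

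Therefore $w|_\ell$ is zero or has at most two distinct zeros. The lines through $e_0$ with this property form a closed subset of $\Ps^{n-1}_{E_w}$. It has a point over the purely transcendental extension $E'$ of the infinite field $E_w$. Hence it has a point over $E_w$.
\end{proof}

\section{Heights of points}\label{secHei}
In this section we prove Theorem~\ref{thmHeight}. Suppose that it is false. Consider the pairs $\iota=(\Phi,C)$, where $\Phi$ is a nonzero polynomial over $k(t)$ in the components of a form of degree $d$ on $\Ps^n$, and $C$ is a positive integer. For each $\iota$ choose a counterexample $(L_\iota,f_\iota,P_\iota)$, and put $B_\iota=B_{L_\iota}(f_\iota)$. The sets
\[ \{(\Phi',C')\mid \Phi\mbox{ divides }\Phi',\ C'\geq C\}\]
have the finite intersection property. Fix an ultrafilter that contains all of them.

The ultraproduct $\cK$ of the $L_\iota$, together with the ultraproduct of the $L_\iota^Q$, is a $Q$-field. We obtain a form $f$ over $\cK$ and a point $P\in X_f(\cK)$. We call a point $y=(y_\iota)$ of a projective space over $\cK$ \emph{small} if there is a constant $C$ such that $h_{L_\iota}(y_\iota)\leq CB_\iota$ for all $\iota$ in some member of the ultrafilter. By construction:
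\begin{itemize}
\item[(a)] the components of $f$ are algebraically independent over $\kappa$;
\item[(b)] the point $P$ is not small, and it lies on no small line contained in $X_f$.
\end{itemize}
By (a), the form $f$ has no configuration of a type that we discarded in Section~\ref{secJet}.

\begin{lemma}\label{lemLarge}
Let $y\in Z_n^\circ(\cK)$ be a configuration of $f$ that is not small. Then there is an $\eta\in\GL_{n+1}(\cK)$ with $\eta o=y$ such that $w=f\circ\eta$ is exceptional and $c(w)\leq r_n$.
\end{lemma}
\begin{proof}
The point $y$ lies in an open affine space in $Z_n$. Let $z$ be the tuple of its $\dim Z_n$ coordinates there. Then $y$ is defined over $E_z$, so we can choose $\eta\in\GL_{n+1}(E_z)$. From $f=w\circ\eta^{-1}$ we get $R_f\subset R_wR_z$. By (a) this gives
\[ \trdeg(R_w/\kappa)\geq Q(\dim S_d-\dim Z_n).\]
Since $\dim A_n=\dim S_d-\rank\cE$, we find $c(w)\leq r_n$.

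Let $F$ be an extension of $f$ to $\Ps^M$, and let $\delta\in\GL_{M+1}$ satisfy $(\delta y)_0\neq0$. The expression $\Lambda(F\circ\delta^{-1},\delta y)$ is a rational function over $\cK$ of the components of $\delta$ and of the new coefficients of $F$. It is regular wherever $\det\delta\neq0$ and $(\delta y)_0\neq0$.

Suppose first that all these components lie in $\kappa$. A fixed element of $k(t)$ has height $O([L_\iota:k(t)])$ in $L_\iota$. So $B_{L_\iota}(F_\iota\circ\delta^{-1})=O(B_\iota)$, and $\delta y$ is not small. By Proposition~\ref{prpJet}(1) we have $\Lambda(F\circ\delta^{-1},\delta y)=0$. As $\kappa$ is infinite, the rational function vanishes identically.

Now let $F$ be any extension of $f$ over $\cK$, and let $\gamma\in(\fg_M)_\cK$ be invertible. Put $\tilde\eta=\operatorname{diag}(\eta,1)$ and $\delta=\gamma_0\gamma^{-1}\tilde\eta^{-1}$. Then $\delta y=\gamma_0o$, and therefore
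\[ \Psi(F\circ\tilde\eta\circ\gamma)=\Lambda(F\circ\delta^{-1},\delta y)=0.\]
Every extension of $w$ is of the form $F\circ\tilde\eta$. So $w$ is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmHeight}]
Apply Lemma~\ref{lemLarge} to the configuration $P$ of type I. Together with Proposition~\ref{prpCodim} it gives
\[ d-n-2<c(w)\leq n-1.\]
If $d\geq2n+1$, this is a contradiction.

So assume that $p>d\geq\frac32n+2$. By Proposition~\ref{prpLine} there is a line $\ell$ through $P$, defined over $\cK$, such that $f|_\ell$ is zero or has at most two distinct zeros. In the latter case one of the zeros is $P$. A second zero has multiplicity less than $p$, so it is also defined over $\cK$. We obtain a configuration $y\in Z_n^\circ(\cK)$ with line $\ell$, of the following type:
\begin{itemize}
\item II, if $f|_\ell=0$;
\item III$_d$, if there is only one zero;
\item III$_{d-1}$, if the multiplicities are $d-1$ and $1$, where we mark the multiple zero;
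\item IV$_{a,b}$, if the multiplicities are $a,b\geq2$.
\end{itemize}

Suppose that $y$ is not small, and let now $w$ be the form that Lemma~\ref{lemLarge} attaches to $y$. We check that $A_n=I_1S_{d-1}+\fg_n\cdot w$. The quotient $A_n/I_1S_{d-1}$ is zero for type II. For the types III$_d$ and IV it is spanned by $w$, which lies in $\fg_n\cdot w$ by Euler's formula. For type III$_{d-1}$ it is spanned by $x_0x_1^{d-1}$ and $x_1^d$, and the coefficient of $x_0x_1^{d-1}$ in $w$ is nonzero. So it is spanned by $w$ and $x_1\partial w/\partial x_0$, which both lie in $\fg_n\cdot w$. Proposition~\ref{prpCodim} now gives
\[ d-n-2<c(w)\leq r_n\leq2n-d,\]
contrary to the assumption on $d$.

Hence $y$ is small, and so is $\ell$. By (b) we have $f|_\ell\neq0$. The line $\ell$ is spanned by two vectors whose entries are, up to sign, $0$, $1$ or ratios of its Pl\"ucker coordinates. In this basis the coefficient vector of $f|_\ell$ is small. By Gauss's lemma the zeros of $f|_\ell$ are small. So $P$ is small, which contradicts (b).
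\end{proof}

\section{Densities}\label{secDen}
Let $K$ be a global function field with constant field $\F_q$ and genus $g$. Choose $t\in K$ such that $K/\F_q(t)$ is finite and separable, and let $k=\overline{\F}_q$. Put $N=\binom{n+d}{d}$. For a divisor $D$ on $K$ we regard the elements of $H^0(D)^N$ as forms of degree $d$ on $\Ps^n_K$. The elements $1,t,\dots,t^{Q-1}$ form a basis of $K$ over $K^Q$, so the components of such a form lie in $K^Q$.

\begin{lemma}\label{lemDen}
Let $\Phi$ be a nonzero polynomial over $k(t)$ in the components of a form. For divisors $D$ of degree $e\to\infty$, the fraction of $f\in H^0(D)^N$ with $\Phi(f)=0$ is $O(q^{-e/Q})$.
\end{lemma}
\begin{proof}
We decouple the derivatives as in \cite[Lemma 2.6]{Poo}. Let $D_\infty$ be the polar divisor of $t$. Let $b$ be the largest integer such that $D-Q(b+1)D_\infty$ has degree at least $g$. By Riemann--Roch this divisor has a nonzero section $u$. Choose $f_0\in H^0(D)^N$ and $\beta_0,\dots,\beta_{Q-1}\in H^0(bD_\infty)^N$ uniformly and independently. Then
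\[ f=f_0+u\sum_{i=0}^{Q-1}t^i\beta_i^Q,\]
where powers are taken coordinatewise, is uniformly distributed in $H^0(D)^N$.

Fix $f_0$. The $ut^i$ form a basis of $K$ over $K^Q$. So the components of $f$ are obtained from the $NQ$ coordinates of the $\beta_i^Q$ by an invertible affine transformation. Hence $\Phi(f)$ is a nonzero polynomial of degree $\deg\Phi$ in these coordinates. They are independent and uniformly distributed on a set with $\#H^0(bD_\infty)$ elements. By the Schwartz--Zippel lemma, the probability that $\Phi(f)=0$ is at most $\deg\Phi/\#H^0(bD_\infty)$. Since $b\deg D_\infty=e/Q+O(1)$, this is $O(q^{-e/Q})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainThm}]
Take $\Phi$ as in Theorem~\ref{thmHeight}. By Section~\ref{secHei} we may take it to be a polynomial in the components. If $d\geq2n-2$, then $r_n<0$ for type II, so the forms that vanish on a line lie in a proper closed subset of $S_d$. In this case we multiply $\Phi$ by a nonzero polynomial that vanishes on this subset.

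For large $e$, choose an effective divisor $D$ in each of the divisor classes of degree $e$. The number of these classes does not depend on $e$. Every hypersurface of height $e$ has an equation $f\in H^0(D)^N$ for one of these $D$. Call the hypersurface good if it has such an equation with $\Phi(f)\neq0$. By Lemma~\ref{lemDen}, only $O(q^{Ne-e/Q})$ hypersurfaces of height $e$ are not good. The number of points of height $e$ in $\Ps^{N-1}(K)$ is asymptotic to a positive constant times $q^{Ne}$, see \cite{Wan}. So the good hypersurfaces have density one.

Let $X=X_f$ be good and let $L/K$ be finite and separable. The compositum $Lk$ is a finite separable extension of $k(t)$. It has the same genus as $L$, and $h_{Lk}=h_L$ on $L$-points. Since $D$ is effective of degree $h_K(X)$, we have
\[ B_{Lk}(f)\leq g_L+[L:K]\left(h_K(X)+[K:\F_q(t)]\right).\]
As $h_K(X)\geq1$, statement (1) follows from Theorem~\ref{thmHeight}. Over $L$ there are only finitely many points and lines of bounded height, which gives (2). If $d\geq2n-2$, then $X$ contains no line, and (3) follows.
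\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} G. B\'erczi and F. Kirwan, \emph{Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. 235 (2024).
\bibitem{Bui} A. Buium, \emph{Intersections in jet spaces and a conjecture of S. Lang}, Ann. of Math. 136 (1992).
\bibitem{Cad} B. Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207.
\bibitem{ClR} H. Clemens and Z. Ran, \emph{Twisted genus bounds for subvarieties of generic hypersurfaces}, Amer. J. Math. 126 (2004).
\bibitem{CR} I. Coskun and E. Riedl, \emph{Clustered families and applications to Lang-type conjectures}, arXiv:2010.11301.
\bibitem{Dem} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).
\bibitem{GR} H. Gillet and D. R\"ossler, \emph{Rational points of varieties with ample cotangent bundle over function fields}, Math. Ann. 371 (2018).
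\bibitem{GHX1} B. Guo, L. Hou and S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.
\bibitem{GHX2} B. Guo, L. Hou and S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.
\bibitem{Hru} E. Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Kim} M. Kim, \emph{Geometric height inequalities and the Kodaira--Spencer map}, Compositio Math. 105 (1997).
\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Lang} S. Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. 14 (1986).
\bibitem{Mer} J. Merker, \emph{Complex projective hypersurfaces of general type: toward a conjecture of Green and Griffiths}, arXiv:1005.0405.
\bibitem{Mou} C. Mourougane, \emph{Families of hypersurfaces of large degree}, J. Eur. Math. Soc. 14 (2012).
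\bibitem{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem{RY} E. Riedl and D. Yang, \emph{Applications of a Grassmannian technique to hyperbolicity, Chow equivalency, and Seshadri constants}, J. Algebraic Geom. 31 (2022).
\bibitem{Sam} P. Samuel, \emph{Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell}, Publ. Math. IH\'ES 29 (1966).
\bibitem{Shi} T. Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974).
\bibitem{Szp} L. Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981).
\bibitem{Voi} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996); correction, ibid. 49 (1998).
\bibitem{Voj} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. 1239, Springer, 1987.
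\bibitem{Wan} D. Wan, \emph{Heights and zeta functions in function fields}, in: The arithmetic of function fields, de Gruyter, 1992.
\end{thebibliography}

\end{document}
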